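# Near-maximal separations and a small-box equivalence between turnstile streaming and linear sketching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kallaugher and Price gave a problem that is solvable in $O(\log n)$ space on binary turnstile streams but needs linear sketches of $\widetilde\Omega(n^{1/3})$ bits. We improve the lower bound to $n^{1-\gamma}$ for any fixed $\gamma>0$, and to $n/\log^4 n$ against polylogarithmic space. We also determine, up to a polynomial, how large the intermediate frequencies must be for such separations to disappear. Suppose the final entries are bounded by $M$ and the space is $S$. On polynomial-length streams, separations persist with intermediate entries as large as $M\sqrt S/\operatorname{polylog}(nM)$. Conversely, every algorithm that tolerates entries of size $MS\operatorname{polylog}(nM)$, on streams of only $nS\operatorname{polylog}(nM)$ updates, can be replaced by $O(S)$ linear measurements.

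## 1. Introduction

### Model

A *problem* has an input set $\mathcal X\subseteq\{-M,\dots,M\}^n$ and a finite set of outputs, and it specifies which outputs are valid for each input. A *stream* is a sequence of updates $x_i\gets x_i+\Delta$ with $\Delta\in\mathbb Z$, starting at $0$ and ending in $\mathcal X$. Its *length* is the number of updates. Its *height* is the largest $\ell_\infty$ norm of an intermediate vector. It is *binary* if all intermediate vectors lie in $\{0,1\}^n$.

An *$S$-bit algorithm*, $S\ge1$, is a distribution over deterministic one-pass programs with at most $2^S$ states. Transitions may depend on the time step. An *$s$-bit linear sketch* is a distribution over pairs consisting of a decoder and a homomorphism from $\mathbb Z^n$ to an abelian group of order at most $2^s$. Error is worst-case over streams or inputs, and is $1/3$ unless stated otherwise.

### Previous results

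Li, Nguyen and Woodruff [LNW] converted turnstile algorithms into linear sketches, assuming correctness on streams of at least doubly exponential length. Ai, Hu, Li and Woodruff [AHLW] extended this to nonnegative streams, and to height $2M$ when $M$ is exponentially large. For XOR updates, length $\widetilde O(n^2)$ suffices [HLY].

Kallaugher and Price [KP] showed that some such assumption is necessary. They gave problems that need $\Omega((n/\log n)^{1/3})$-bit sketches but are solvable in $O(\log n)$ bits on binary streams, or in $O(\log n\log M)$ bits at height $2M-1$. Their algorithm does not extend to height $2M$. They also separated the models for triangle counting on short streams, again with exponent $1/3$. Chao, Cen, Ma and Wang [CCMW] recently proved a polynomial gap for spanning forests, under a deletion promise and with very small error.

The strongest known equivalence is due to Jiang, Liu and Yu [JLY]. For inputs with $\|x\|_2\le D$, an $S$-bit algorithm that is correct on all unit-update streams of length $\operatorname{poly}(D,n)$ yields an $O(S)$-bit sketch. Their streams have height polynomial in $n$, even when $S$ is logarithmic and $M=1$.

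### New results

**Theorem 1 (separations).** Let $4\le q\le\log n$, $M\ge1$ and $R\ge2$ be integers.

**(a)** There is an explicit promise decision problem on $\{0,1\}^n$ that is solvable in $O(q^3\log n)$ bits on binary streams of any length, while every linear sketch for it needs
$$\Omega\big(n^{1-2/q}/(q\log n)^2\big)$$
bits. The same lower bound holds for a problem on $\{\pm M\}^n$ that is solvable in $O(q^3\log n\log 2M)$ bits on streams of height at most $2M-1$ and any length.

**(b)** There is a promise decision problem on $\{\pm M\}^n$ that is solvable in $O(R^2q^2\log n\,\log(RM)\log 2L)$ bits on streams of height at most $RM$ and length at most $L$, while every linear sketch for it needs
$$\Omega\big(n^{1-2/q}/(R^2q\log n)^2\big)$$
bits.

For constant $q$, part (a) keeps the space bounds of [KP] and replaces their exponent $1/3$ by any constant below $1$. For $q=\lfloor\log n\rfloor$ it gives $O(\log^4n)$ versus $\Omega(n/\log^4n)$. This is maximal up to logarithms, since $x\bmod 2$ is an $n$-bit sketch. Part (b) passes the height barrier $2M$.

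**Theorem 2 (equivalence).** For every $\eta>0$ there is a constant $C$ such that the following holds. Suppose an $S$-bit algorithm solves a problem with error at most $\delta$ on all streams with
$$\text{length}\le CnS\log^3(2nM),\qquad \text{height}\le CMS\log^9(2nM).$$
Then for every integer $p\ge CnM$, the problem is solved with error at most $\delta+\eta$ by a linear sketch $x\mapsto Ax\bmod p$, where $A$ has at most $CS$ rows.

The proof needs correctness only on streams that also satisfy $\sum|\Delta|\le CnMS^{3/2}\log^9(2nM)$. It therefore applies to time-independent unit-update algorithms at that length. For nonnegative inputs it applies to algorithms for nonnegative streams: add the height bound to every coordinate at the start and remove it at the end. As in [LNW, JLY], the reduction is nonuniform.

The height in Theorem 2 is optimal up to a polynomial. Take $M=1$, $q=\lfloor\log n\rfloor$, $R\le n^{1/7}$ and any polynomial $L$ in Theorem 1(b). Then $S=O(R^2\log^5n)$ bits suffice at height $R$, and sketches are larger by a factor $n^{\Omega(1)}$. So the height that forces linearity lies between $\sqrt S$ and $S$, up to logarithms. We do not determine the exact exponent.

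Our sketch has $O(S\log(2nM))$ bits, a logarithmic factor more than that of [JLY]. Some loss is unavoidable under our weaker hypothesis. Let $n=1$, and distinguish $x\in[0,M/3]$ from $x\in[2M/3,M]$. On the streams of Theorem 2, rounding each update to a multiple of $M/(10L)$ solves this in $O(\log\log M)$ bits. A sketch needs $\Omega(\log M)$ bits, because modulo $k$ the uniform distributions on the two intervals are $O(k/M)$-close.

**Approach to Theorem 2.** As in [LNW, HLY, JLY], we run the algorithm on random updates and cancel them at the end. Our noise, however, is too small to be nearly invariant under translation by the input. We first show that the algorithm cannot distinguish a typical input from a short combination of $\widetilde O(S)$ random vectors, and we require invariance only in those directions. This gives functions that are approximately multiplicative on a small box (Section 4). A stability theorem turns them into true characters of $\mathbb Z^n$ (Section 3). These characters are the rows of the sketch (Section 5).

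Throughout, $e(t)=e^{2\pi it}$, $\mathbb T$ is the complex unit circle, and TV is total variation distance. Information is measured in nats. The notation of Section 2 is local to that section.

## 2. Proof of Theorem 1

### 2.1 The problem

Take $R=2$ for part (a). For a large constant $C_0$, set
$$d=\lceil C_0R^2q\log n\rceil,\qquad m=\Big\lfloor \frac n{(2q+1)d}\Big\rfloor .$$
The claimed lower bound is $\Omega(n^{1-2/q}/d^2)$. We may assume $n^{1-2/q}\ge40d^2$, since otherwise the problem of outputting $x_1$ suffices. Then
$$m^{1-2/q}\ge n^{1-2/q}/(5qd)\ge8.\tag{1}$$

Form $(2q+1)m$ *blocks* of $d$ coordinates each, and fix the final values of any leftover coordinates. Row $0$ has $m$ blocks, and rows $1,\dots,q$ have $2m$ blocks each. A *key* $\alpha\in[m]^q$ defines $m$ disjoint *edges*
$$E_j(\alpha)=\{(0,j),(1,j+\alpha_1),\dots,(q,j+\alpha_q)\},\qquad j\in[m].$$
This pattern of shifted windows is borrowed from bounded-storage cryptography [DM].

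Give each key a nonconstant codeword $c_\alpha\in\{\pm1\}^d$, with $c_\alpha\ne\pm c_\beta$ for $\alpha\ne\beta$. For part (a), use $(1,-1)$ followed by a padded binary encoding of $\alpha$.

For part (b), call $y\in\mathbb R^d$ *loud* for $\alpha$ if $|\langle y,c_\alpha\rangle|\ge Md/2$. We require in addition:

> (∗) Every $y$ with $\|y\|_\infty\le RM$ is loud for fewer than $k=16R^2$ keys.

Random codewords have this property. A violation gives a signed sum of $k$ distinct codewords with $\ell_1$ norm at least $kd/(2R)=2d\sqrt k$. A fixed signed sum has expected norm at most $d\sqrt k$. By the bounded differences inequality, it reaches $2d\sqrt k$ with probability at most $e^{-d/2}$. There are at most $(2n^q)^k$ signed sums, so a union bound applies. The other two conditions on the code also hold with high probability.

An input is specified by a key $\alpha$ and a sign $z_v$ for each block $v$. Block $v$ equals $Mz_vc_\alpha$, or $(\mathbf 1+z_vc_\alpha)/2$ in the binary version. The promise is that for some $\chi\in\{\pm1\}$,
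$$\prod_{v\in E_j(\alpha)}z_v=\chi\qquad\text{for all }j\in[m].$$
The task is to output $\chi$.

### 2.2 The sketching lower bound

Choose $\alpha$, $\chi$ and the signs $z$ of rows $1,\dots,q$ independently and uniformly. Put $y_j=\prod_{i=1}^q z_{i,j+\alpha_i}$, and give row $0$ the signs $\chi y$. Fix a deterministic $s$-bit sketch.

For each position $t\in[d]$ and each possible value of $c_\alpha(t)$, record the contribution to the sketch of the $t$-th coordinates of all blocks in rows $1,\dots,q$. This record $\Pi$ depends only on $z$ and takes at most $2^{2ds}$ values. By linearity, $(\Pi,\alpha,\chi y)$ determines the sketch.

Let $p=m^{1-2/q}/4\ge2$. Fix $j$, and let $g(\Pi,\alpha,y_{<j})\in\{\pm1\}$ be any predictor for $y_j$. For each fixed value $\pi$ of the record, define
$$F_\pi(z)=\mathbb E_\alpha\big[y_j\,g(\pi,\alpha,y_{<j})\big].$$
We use the inequality $\|\sum_t D_t\|_p^2\le(p-1)\sum_t\|D_t\|_p^2$, valid for martingale differences and $p\ge2$ [Rio].

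Let $F_{\alpha_1,\dots,\alpha_i}$ be the same average taken over $\alpha_{i+1},\dots,\alpha_q$ only. It equals $z_{i,j+\alpha_i}$ times a function of the other rows and the earlier entries of row $i$. As $\alpha_i$ increases, these functions are therefore martingale differences: reveal the other rows first, and then row $i$ from left to right. Hence
$$\|F_{\alpha_1,\dots,\alpha_{i-1}}\|_p\le\sqrt{p/m}\ \max_{\alpha_i}\|F_{\alpha_1,\dots,\alpha_i}\|_p .$$
Iterating gives $\|F_\pi\|_p\le(p/m)^{q/2}=2^{-q}/m$. It follows that
$$\mathbb E\big[y_j\,g(\Pi,\alpha,y_{<j})\big]\le\mathbb E_z\max_\pi|F_\pi(z)|\le 2^{2ds/p-q}/m .$$

By a hybrid argument over $j$, replacing $y$ by independent uniform signs changes the law of $(\Pi,\alpha,y)$ by at most $\frac12\,2^{2ds/p-q}$ in TV. If $s\le pq/(4d)$, this is at most $1/8$. The laws of the sketch for the two values of $\chi$ are then within $1/4$, so the success probability is at most $5/8<2/3$. By averaging over the sketch's randomness and using (1), we conclude that
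$$s>\frac{pq}{4d}\ge \frac{n^{1-2/q}}{80d^2}.$$

### 2.3 The algorithm for part (a)

We use two ideas of [KP]: some block settles first, and one coordinate of a block reveals its sign. The *pattern* of a block is its vector of signs in $\{-1,0,1\}^d$. In the binary version, the pattern is $2x_v-\mathbf 1$, and we take $M=1$ below.

Choose a uniformly random block $u$ and track it exactly. Whenever its pattern changes, discard all other records. If the new pattern is $\pm c_\alpha$ and $u$ lies on an edge of $\alpha$, start recording the current, minimum and maximum displacement of every coordinate in the other blocks of that edge.

Suppose a recorded coordinate ends at least $M$ above a value it took during the recording. Then its final value is the larger of the two allowed values. Otherwise the earlier value would have been at most $-2M$, or negative in the binary version. The symmetric statement holds for a drop of at least $M$. In either case, call the coordinate *certified*.

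At the end, block $u$ reveals $\alpha$ and $z_u$. If $u$ lies on an edge and every other block of that edge has a certified coordinate, we know all their signs and output the product. Otherwise we give no answer. An answer is never wrong.

Let $t_v\ge1$ be the last time the pattern of block $v$ changes. These times are distinct. Suppose $u$ minimizes $t_v$ on its edge. For every other block $v$ of the edge, time $t_v-1\ge t_u$ falls within the final recording. At that time, some coordinate of $v$ is at distance at least $M$ from its final value, so it is certified.

Thus we answer with probability at least $1/(2q+1)$. Running $O(q)$ copies gives error at most $1/3$. The space, including the random bits, is $O(q^2d\log2M)=O(q^3\log n\log 2M)$.

### 2.4 The algorithm for part (b)

Track exactly $h=O(q\log2L)$ independent uniformly random blocks. Independently choose a uniform $j\in[m]$. A key is *active* while some sampled block is loud for it. By (∗), at most $hk$ keys are active at once.

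For each active key $\beta$ and each $v\in E_j(\beta)$, maintain the change in $\langle x_v,c_\beta\rangle$ since the last time $\beta$ was inactive. Discard these counters when $\beta$ becomes inactive. At the end, read the true key $\alpha$ from a sampled block, and output the product of the signs of its $q+1$ counters.

With probability at least $9/10$, the key $\alpha$ is active at every time when at least $m/10$ blocks are loud for it. Indeed, the failure probability is at most $L\big(1-\frac1{10(2q+1)}\big)^h\le1/10$.

Condition on such a sample, and let $t_0$ be the last time $\alpha$ is inactive. This time exists because $\alpha$ is inactive initially and active at the end. Fewer than $m/10$ blocks are loud for $\alpha$ at time $t_0$. The edges are disjoint and $t_0$ is independent of $j$, so $E_j(\alpha)$ avoids these blocks with probability at least $9/10$. In that case each counter is within $Md/2$ of $Mdz_v$, and the output is $\chi$.

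The space, including the random bits, is
$$O\big(hd\log(RM)+hkq\log(nRM)\big)=O\big(R^2q^2\log n\,\log(RM)\log2L\big).\qquad\blacksquare$$

## 3. Approximate characters on a small box

**Theorem 3 (stability).** Let $0<\varepsilon<1/2$. For a large absolute constant $C_1$, put
$$\ell=\lceil C_1\log(2nM/\varepsilon)\rceil,\qquad b=\lceil C_1M\sqrt\ell\,\rceil,\qquad K=\{-b,\dots,b\}^n.$$
Let $f:K+K\to\mathbb T$ be a random function such that
$$\mathbb E|f(x)f(y)-f(x+y)|^2=O(\varepsilon)\qquad\text{for all }x,y\in K.$$
Let $X\in\{-M,\dots,M\}^n$ be random and independent of $f$. Then there is $\theta\in\mathbb R^n$, depending only on $f$ and the law of $X$, such that
$$\mathbb E|f(X)-e(\theta\cdot X)|^2=O(\ell^3\varepsilon).$$

We use the Harrow–Montanaro product test [HM, Theorem 1], stated here for functions.

**Product test.** Let $F:\{0,1\}^n\to\mathbb C$ satisfy $\mathbb E|F|^2=1$. Let $V,V'$ be independent and uniform, and obtain $\tilde V,\tilde V'$ by swapping their entries on a uniformly random set of coordinates. Put $P=\mathbb E\,F(V)F(V')\overline{F(\tilde V)F(\tilde V')}$. Then some product function $g(v)=\prod_ig_i(v_i)$ satisfies $\mathbb E|F-g|^2=O(1-P)$, with an absolute constant.

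The *phase* of a complex number $z$ is $z/|z|$, or $1$ if $z=0$.

**Lemma 4.** Let $V,V'$ be i.i.d., either uniform on $\{0,1\}^n$ or nondegenerate centered Gaussian. Let $F,H$ be complex functions of modulus at most $1$, Lipschitz in the Gaussian case. Put
$$\beta=1-\operatorname{Re}\mathbb E\,F(V)F(V')\overline{H(V+V')}.$$
Then, with an absolute constant,
$$\inf_{\kappa\in\mathbb T,\ \theta\in\mathbb R^n}\mathbb E|F(V)-\kappa\, e(\theta\cdot V)|^2=O(\beta).$$

*Proof.* We may assume that $\beta$ is below a small constant.

*The cube.* We have $\mathbb E(1-|F|)\le\beta$ and $\mathbb E|F(V)F(V')-H(V+V')|^2\le2\beta$. So we may replace $F$ by its phase, at squared cost $O(\beta)$. Swapping preserves both the law and the sum of $(V,V')$, so $1-P=O(\beta)$. Take $g$ from the product test and replace each $g_i$ by its phase. The resulting function $\tilde g$ satisfies $|\tilde g-g|=|1-|g||\le|F-g|$. A $\mathbb T$-valued product function on the cube has the form $\kappa\, e(\theta\cdot v)$.

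*Binomials.* We next prove the same statement when $V$ is the vector of row sums of a uniform $n\times k$ bit matrix $\xi$. The cube case approximates $F(V)$ by $\kappa\, e(\sum\theta_{ij}\xi_{ij})$. Cyclically shifting the columns by $t$ preserves $V$, so
$$\mathbb E\,\Big|e\Big(\sum_{i,j}(\theta_{ij}-\theta_{i,j+t})\xi_{ij}\Big)-1\Big|^2=O(\beta).$$
For every real array $\gamma$,
$$1-\sum\sin^2\pi\gamma_{ij}\ \le\ |\mathbb E\,e(\gamma\cdot\xi)|^2\ \le\ \exp\Big(-\sum\sin^2\pi\gamma_{ij}\Big).\tag{2}$$
The upper bound gives $\sum_{i,j}\sin^2\pi(\theta_{ij}-\theta_{i,j+t})=O(\beta)$. Average over $t$, and choose the best entry $\theta_i$ of each row. Then $\sum_{i,j}\sin^2\pi(\theta_{ij}-\theta_i)=O(\beta)$. By the lower bound in (2), replacing $\theta_{ij}$ by $\theta_i$ and adjusting $\kappa$ has squared cost $O(\beta)$.

*Gaussians.* After a linear change of variables, the Gaussian is standard. Let $V_k$ be binomial as above, put $Y_k=(2V_k-k\mathbf 1)/\sqrt k$, and let $k\to\infty$. The central limit theorem and the binomial case give $\theta_k\in[-\frac12,\frac12]^n$ such that
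$$\rho_k=\mathbb E\,F(Y_k)e(-\theta_k\cdot V_k)\quad\text{satisfies}\quad|\rho_k|\ge1-O(\beta)-o(1).$$
Adding $1$ to the $i$-th coordinate of $V_k$ changes its law by $o(1)$ in TV, and changes $F(Y_k)$ by $o(1)$ uniformly. So $\rho_k=e(-\theta_{k,i})\rho_k+o(1)$, which forces $\theta_k\to0$.

Adding an independent uniform point of $[0,1]^n$ to $V_k$ therefore changes $\rho_k$ by $o(1)$. After this smoothing, $Y_k$ converges to the Gaussian in TV, by the local limit theorem. Hence $\sup_\theta|\mathbb EF(V)e(-\theta\cdot V)|\ge1-O(\beta)$, which proves the claim. $\square$

*Proof of Theorem 3.* Extend $f$ by $1$ to all of $\mathbb Z^n$. Write $A\approx B$ for $\mathbb E|A-B|^2=O(\varepsilon)$, where the expectation includes $f$. We chain this relation only a bounded number of times. Near-minimizers in Lemma 4 can be taken from a countable dense set, so all choices below are measurable.

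Call a random vector $y\in\mathbb R^n$ *tame* if $\Pr[\|y\|_\infty>b-1]\le\varepsilon$. By the choice of $b$, this covers all mixtures of Gaussians below, since their coordinates have means and standard deviations $O(M)$. All random vectors below are jointly independent of $f$.

**Step 1: rounding noise.** Apply Lemma 4 on the cube for each fixed $f$, with $F=H=f$. We obtain $\theta_0$ and $\kappa_0$ such that $f_1(x)=f(x)e(-\theta_0\cdot x)$ satisfies $f_1(V)\approx\kappa_0$. The function $f_1$ obeys the same hypothesis as $f$.

Let $\zeta$ have independent symmetric coordinates in $\{-1,0,1\}$. We can write $\zeta=V-V'$ with each of $V,V'$ uniform on the cube, by using a common fair bit wherever $\zeta_i=0$. Since $f_1(\zeta)f_1(V')\approx f_1(V)$, we get
$$f_1(\zeta)\approx1.\tag{3}$$

**Step 2: extension to $\mathbb R^n$.** For $u$ uniform in $[0,1)^n$, define $G(y)=\mathbb E_uf_1(\lfloor y+u\rfloor)$. This is the multilinear interpolation of $f_1$. It is Lipschitz and agrees with $f_1$ on $\mathbb Z^n$.

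Given $y$, two independent roundings of $y$ differ by a vector $\zeta$ as in (3). Thus, for tame $y$,
$$\mathbb E(1-|G(y)|^2)=\mathbb E\,|f_1(\lfloor y+u\rfloor)-G(y)|^2=O(\varepsilon).\tag{4}$$
The fractional part $u'$ of $y+u$ is again uniform, and $\lfloor y+u\rfloor+\lfloor y'+u'\rfloor=\lfloor y+y'+u\rfloor$. So whenever $y$, $y'$ and $y+y'$ are tame, with any dependence between them,
$$G(y)G(y')\approx G(y+y').\tag{5}$$

**Step 3: the Gaussian.** Let $\Sigma=\mathbb EXX^{\mathsf T}$ and $Y\sim N(0,I+\Sigma)$. Apply Lemma 4 to this Gaussian for each fixed $f$, with $F=H=G$. By (4) and (5), $\mathbb E\beta=O(\varepsilon)$. We obtain $\theta_1$ and $\kappa_1$ with $G(Y)\approx\kappa_1e(\theta_1\cdot Y)$.

Let $\Gamma(y)$ be the phase of $G(y)e(-\theta_1\cdot y)$. By (4), the function $\Gamma$ also satisfies (5), and $\Gamma(Y)\approx\kappa_1$. Put $\theta=\theta_0+\theta_1$. On $\mathbb Z^n$ we have $\Gamma(x)=f(x)e(-\theta\cdot x)$, so it remains to show that $\Gamma(X)$ is close to $1$.

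**Step 4: reversing the central limit theorem.** This multiscale step is in the spirit of the three-space arguments of [ELP]. Let $Y_0=\gamma X+\xi$, with independent $\gamma\sim N(0,1)$ and $\xi\sim N(0,I)$. Let $Y_{j+1}=\frac12\sum_{i=1}^4Y_j^{(i)}$, using four independent copies of $Y_j$. For fixed $f$, define $s_j,e_j\ge0$ by
$$s_j^2=1-|\mathbb E\,\Gamma(Y_j)|^2,\qquad e_j^2=\mathbb E\,\Big|\prod_{i=1}^4\Gamma(Y_j^{(i)})-\Gamma(Y_{j+1})^2\Big|^2 .$$
Thus $s_j$ is the standard deviation of $\Gamma(Y_j)$. By (5), both terms in the definition of $e_j$ are $\approx\Gamma(2Y_{j+1})$. Hence $\mathbb E_fe_j^2=O(\varepsilon)$.

Given its $4^\ell$ samples of $X$, the vector $Y_\ell$ has law $N(0,I+\hat\Sigma)$, where $\hat\Sigma$ is their empirical second moment matrix. The formula for Gaussian relative entropy and Pinsker's inequality give
$$\mathrm{TV}(Y_\ell,Y)=O(\mathbb E\|\hat\Sigma-\Sigma\|_F)=O(nM^22^{-\ell})=O(\varepsilon).$$
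So $\mathbb E_fs_\ell^2=O(\varepsilon)$. Consequently $E=s_\ell+\sum_{j<\ell}e_j$ satisfies $\mathbb E_fE^2=O(\ell^2\varepsilon)$.

We claim that $s_0\le6\sqrt\ell\,E$ for every $f$. Since $s_0\le1$, we may assume $E\le1/(6\sqrt\ell)$. The fourfold product has variance $1-(1-s_j^2)^4$. Squaring is $2$-Lipschitz on the unit disc, so $\Gamma(Y_{j+1})^2$ has standard deviation at most $2s_{j+1}$. With $z=s_{j+1}+e_j$, this gives
$$\frac{4s_j^2}{1+4s_j^2}\le1-(1-s_j^2)^4\le4z^2 .$$
If $z\le3E$, then $4z^2\le1/\ell$, and so $s_j\le z(1-4z^2)^{-1/2}\le(1+1/\ell)z$. Downward induction on $j$ maintains $z\le3E$ and gives
$$s_j\le(1+1/\ell)^{\ell-j}\Big(s_\ell+\sum_{i=j}^{\ell-1}e_i\Big)\le3E.$$
This proves the claim. Therefore $\mathbb E_fs_0^2=O(\ell^3\varepsilon)$.

**Step 5: conclusion.** Let $t$ be uniform in $[-1,0]$. The laws of $tX+\xi$ and $(t+1)X+\xi$ are each at most $5$ times the law of $Y_0$. So the values of $\Gamma$ at both points are within mean square $O(\ell^3\varepsilon)$ of $\mathbb E[\Gamma(Y_0)\mid f]$. By (5),
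$$\Gamma(X)\,\Gamma(tX+\xi)\approx\Gamma((t+1)X+\xi).$$
Hence $\mathbb E|\Gamma(X)-1|^2=O(\ell^3\varepsilon)$. $\blacksquare$

## 4. From algorithms to approximate characters

Let $b\ge M$ and $K=\{-b,\dots,b\}^n$. A *model* consists of:

- a probability space $(\Omega,\lambda)$, with functions $f_v:\Omega\to\mathbb T$ for $v\in K+K$;
- a labeling $J:\mathcal X\to[2^S]$;
- for each label $j$, an output distribution $\mathcal O_j$ and a vector $\phi_j$ in a Hilbert space containing $L^2(\lambda)$, such that
$$\mathrm{TV}(\mathcal O_j,\mathcal O_{j'})\le\|\phi_j-\phi_{j'}\|.\tag{6}$$

**Proposition 5.** Let $S\le n$ and $0<\varepsilon<1/2$. Put $B=C_2bS\varepsilon^{-5/2}\log(2n/\varepsilon)$ for a large absolute constant $C_2$. Suppose an $S$-bit algorithm has error at most $\delta$ on streams with length at most $C_2nS/\varepsilon$, height at most $B$, and $\sum|\Delta|\le n\sqrt S B$. Then for every distribution $\mu$ on $\mathcal X$ there is a random model such that, for an independent $X\sim\mu$:

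- **(A)** $\mathbb E\|f_xf_y-f_{x+y}\|^2=O(\varepsilon)$ for all $x,y\in K$;
- **(B)** $\mathbb E\|f_X-\phi_{J(X)}\|^2=O(\varepsilon)$;
- **(C)** a sample from $\mathcal O_{J(X)}$ is invalid for $X$ with probability at most $\delta+\varepsilon$.

We first show that a small memory cannot detect one extra vector in a random subset sum. Define a distribution $\mathcal D$ on $\{0,1\}^r$ as follows. Choose $j\in\{0,\dots,r-1\}$ uniformly, and then a uniformly random set of $j$ coordinates. Put fair bits on that set and zeros elsewhere.

**Lemma 6.** Let $v$ and the columns $u_1,\dots,u_r$ of a matrix $U$ be i.i.d. integer vectors. Let $\sigma$ be a random variable with at most $2^S$ values. Assume that $v$ is independent of $(\sigma,U)$, and that permuting the columns of $U$ preserves the law of $(\sigma,U)$. Then for every function $T$ with at most $2^S$ values,
$$\mathbb E_{\sigma,U,v}\,\mathrm{TV}\big(T(\sigma,v+Ua),\,T(\sigma,Ua)\big)=O(\sqrt{S/r}),$$
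where the two laws are over $a\sim\mathcal D$ only.

*Proof.* Let $\xi_1,\xi_2,\dots$ be independent fair bits. Let $d_j(\sigma,u_{\le j},v)$ be the same distance with $Ua$ replaced by $\sum_{i\le j}\xi_iu_i$. By convexity and symmetry, the left side is at most $\frac1r\sum_{j<r}\mathbb E\,d_j(\sigma,u_{\le j},v)$.

Put $I_j=I(\sigma;u_{j+1}\mid u_{\le j})$. The chain rule gives $\sum_jI_j\le S$. By Pinsker's inequality, replacing $v$ by $u_{j+1}$ changes $\mathbb E\,d_j$ by at most $\sqrt{I_j}$.

Now let $Q=T(\sigma,\sum_{i\le j+1}\xi_iu_i)$. The bits are independent, so $\sum_{i\le j+1}I(\xi_i;Q\mid\sigma,u_{\le j+1})\le S$. By symmetry, all terms in this sum are equal. Pinsker's inequality applied to the last term gives
$$\mathbb E\,d_j(\sigma,u_{\le j},u_{j+1})\le\sqrt{2S/(j+1)}.$$
Finally, $\frac1r\sum_{j<r}\big(\sqrt{I_j}+\sqrt{2S/(j+1)}\big)=O(\sqrt{S/r})$. $\square$

*Proof of Proposition 5.* Conditions (B) and (C) are preserved under mixtures of random models, and $K\times K$ is finite. By the minimax theorem, it suffices to achieve (B), (C), and (A) on average over $(x,y)\sim\pi$, for an arbitrary distribution $\pi$ on $K\times K$.

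**The random stream.** Set
$$m=\lceil S/\varepsilon\rceil,\qquad r=\lceil S/\varepsilon^2\rceil,\qquad h=\lceil\sqrt{r/\varepsilon}\,\rceil.$$
Let $\nu$ be the uniform mixture of the eight laws of $\pm x$, $\pm y$, $\pm(x+y)$ and $\pm X$. Let $U$ have $r$ independent columns drawn from $\nu$.

A random *word* $w=(s,t,a,a')$ has one of seven equally likely types. In the first six types, $a$ and $a'$ are independent samples from $\mathcal D$, and $(s,t)$ is independently distributed as
$$(x,y),\quad(0,y),\quad(y,0),\quad(x+y,0),\quad(X,0),\quad\text{or}\quad(0,0).$$
The seventh type is $(X,0,0,0)$. Define $D(w)=(s+t,\,a-a')\in\mathbb Z^n\times\mathbb Z^r$.

To *feed* a vector means to apply its $n$ coordinates as $n$ updates. Draw independent words $w_1,\dots,w_m$. In round $j$, feed $s_j+Ua_j$ and then $t_j-Ua'_j$. After the last round, feed $Ug_0$. Here $g_0\in\mathbb Z^r$ has independent coordinates, each equal to $i$ with probability proportional to $\max(h-|i|,0)^2$. Let $W$ be the resulting state of the algorithm.

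**A round in which only the sum matters.** Condition on the algorithm's coins, on $U$, and on the total $\sum_jD(w_j)+(0,g_0)$. The state $W$ carries at most $S$ nats about $(w_1,\dots,w_m)$. By the chain rule, there is a fixed $k\in[m]$ such that
$$I\big(w_k;W\mid\mathcal P,\ D(w_k)+N\big)\le S/m\le\varepsilon,\tag{7}$$
where
$$\mathcal P=(\text{coins},U,w_{<k}),\qquad N=(Z,g)=\sum_{j>k}D(w_j)+(0,g_0).$$
The variables $\mathcal P$, $w_k$ and $N$ are independent. Let $\rho$ be the law of $N$.

The following objects depend on $\mathcal P$:

- $\sigma$ is the state before round $k$, and $\sigma[w]$ is the state after it when $w_k=w$.
- $Q_j(\cdot\mid N)$ is the law of $W$ given $N$, when the run is continued from state $j$ after round $k$.
- $P(\cdot\mid z)$ is the law of $W$ given $D(w_k)+N=z$. It is an arbitrary distribution if this event has probability zero.

Define unit vectors in the complex space $\ell^2(\mathbb Z^n\times\mathbb Z^r\times[2^S])$ by
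$$\phi_j(N,W)=\sqrt{\rho(N)\,Q_j(W\mid N)},\qquad \psi_z(N,W)=\sqrt{\rho(N)\,P(W\mid z+N)}.$$
For probability vectors, $\|\sqrt{p_1}-\sqrt{p_2}\|^2\le\mathrm{KL}(p_1\|p_2)$. So (7) gives $\mathbb E\|\phi_{\sigma[w]}-\psi_{D(w)}\|^2\le\varepsilon$.

For $c\in\mathbb Z^r$, let $\tau_c$ be the unitary shift $(\tau_cF)(Z,g,W)=F(Z,g+c,W)$. Abbreviate $\psi_{(v,0)}$ to $\psi_v$. For $c\in\{-1,0,1\}^r$,
$$\|\tau_c\psi_v-\psi_{(v,c)}\|^2=\sum_N\Big(\sqrt{\rho(N+(0,c))}-\sqrt{\rho(N)}\Big)^2=O(r/h^2)=O(\varepsilon).$$
To see the bound, note that a unit shift of one coordinate of $g_0$ has squared Hellinger distance $O(h^{-2})$. This distance is subadditive over independent coordinates and does not increase under convolution.

Write $F\approx F'$ for $\mathbb E\|F-F'\|^2=O(\varepsilon)$. We have shown that for a word of each of the seven types,
$$\phi_{\sigma[w]}\approx\tau_{a-a'}\psi_{s+t}.\tag{8}$$

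**Replacing vectors by shifts.** Let $T(\sigma,v)$ be the state reached by feeding $v$ at the start of round $k$. Permuting the columns of $U$, together with the coordinates of all $a_j$ and $a_j'$, preserves their joint law and does not change the vectors fed before round $k$. So Lemma 6 applies for each setting of the coins.

Given $\mathcal P$, sample for every $v\in K+K$ a pair $(A_v,A_v^0)$ with both marginals $\mathcal D$. Choose the coupling to maximize the probability that
$$T(\sigma,v+UA_v)=T(\sigma,UA^0_v).\tag{9}$$
By Lemma 6, (9) fails with probability $O(\sqrt{S/r})=O(\varepsilon)$ when $v\sim\nu$. The same then holds when $v$ is any of $x$, $y$, $x+y$ or $X$. Put $c_v=A_v^0-A_v$.

Let $(v,t)$ be one of $(x,y)$, $(y,0)$, $(x+y,0)$ and $(X,0)$, and let $a'\sim\mathcal D$ be independent. Given $\mathcal P$, each of the words $(v,t,A_v,a')$ and $(0,t,A_v^0,a')$ has exactly the law of one of the seven types. When (9) holds, they lead to the same state. Applying (8) to both gives
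$$\psi_{v+t}\approx\tau_{c_v}\psi_t.$$
Let $J(x)=\sigma[(x,0,0,0)]$. Using also (8) for the seventh type, we obtain
$$\tau_{c_x}\tau_{c_y}\psi_0\approx\tau_{c_x}\psi_y\approx\psi_{x+y}\approx\tau_{c_{x+y}}\psi_0,\qquad \tau_{c_X}\psi_0\approx\psi_X\approx\phi_{J(X)}.\tag{10}$$

By Bochner's theorem, there is a probability measure $\lambda$ on $\Omega=\mathbb R^r/\mathbb Z^r$ with $\int e(c\cdot\omega)\,d\lambda=\langle\tau_c\psi_0,\psi_0\rangle$ for all $c$. The map $e(c\cdot\omega)\mapsto\tau_c\psi_0$ extends to an isometric embedding of $L^2(\lambda)$. Define $f_v(\omega)=e(c_v\cdot\omega)$. Then (10) gives (B) and the averaged form of (A).

**Outputs.** Define $\mathcal O_j$ as follows. Sample $(Z,g,W)$ from the distribution $\phi_j^2$. From state $W$, feed $-x^{\mathrm{pre}}-Z-Ug$, where $x^{\mathrm{pre}}$ is the sum of the vectors fed before round $k$. Return the algorithm's output. The procedure after sampling does not depend on $j$, and $\mathrm{TV}(p_1,p_2)\le\|\sqrt{p_1}-\sqrt{p_2}\|$. This gives (6).

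Averaged over $\mathcal P$, sampling from $\mathcal O_{J(X)}$ is exactly a run of the algorithm on our random stream with $w_k=(X,0,0,0)$, followed by a last vector that brings the total to $X$. This stream is independent of the coins and has length $(2m+2)n$. It remains to bound its height and $\sum|\Delta|$.

After any complete vector has been fed, the position is a sum of at most $2m$ elements of $K+K$ and a vector $Uc$, where $c$ is independent of $U$. Each coordinate of $c$ is within $h+1$ of a sum of at most $m$ independent symmetric variables in $[-1,1]$. The columns of $U$ are independent and symmetric, with entries bounded by $2b$.

Put $\Lambda=\log(2n/\varepsilon)$, and note that $m,r\le\operatorname{poly}(n/\varepsilon)$. By Hoeffding's inequality and a union bound, the following hold with probability at least $1-\varepsilon$:

- all these vectors $c$ satisfy $\|c\|_\infty=O(h\sqrt\Lambda)$;
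- all of them satisfy $\|Uc\|_\infty=O(b\|c\|_2\sqrt\Lambda)=O(bS\varepsilon^{-5/2}\Lambda)$;
- each of the first $2m$ vectors fed has $\ell_\infty$ norm $O(b\sqrt{r\Lambda})$.

While a vector is being fed, each coordinate holds either its old value or its new value. So for large $C_2$, the height is at most $B$ and $\sum|\Delta|\le n\sqrt SB$. This proves (C). $\blacksquare$

## 5. Proof of Theorem 2

If $S>n$, take $A=I$. So assume $S\le n$. By the minimax theorem, it suffices to construct a sketch for each distribution $\mu$ on $\mathcal X$. After rescaling $\eta$, error $\delta+8\eta$ is enough.

Take $\varepsilon=c/\log^3(2nM)$ for a small constant $c=c(\eta)$, and let $\ell$ and $b$ be as in Theorem 3. Then $\ell^3\varepsilon=O(c\log^3(1/c))$ and $b=O_\eta(M\log^{1/2}(2nM))$. Proposition 5 requires length $O_\eta(nS\log^3(2nM))$ and height $O_\eta(MS\log^9(2nM))$, so it applies.

Draw the model, and then draw $\omega\sim\lambda$. By (A), Theorem 3 applies to the random function $v\mapsto f_v(\omega)$ and gives a vector $\theta_\omega$. Round its coordinates to multiples of $1/p$. This changes $e(\theta_\omega\cdot x)$ by $O(nM/p)$ for $x\in\mathcal X$. Using the rounded vector, put $h_x(\omega)=e(\theta_\omega\cdot x)$. By (B), for $c$ small and $C$ large,
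$$\mathbb E\|h_X-\phi_{J(X)}\|^2\le\eta^3 .$$
Call $x$ *good* if $\|h_x-\phi_{J(x)}\|\le\eta$. By Markov's inequality, $X$ is good with probability at least $1-\eta$. For each label $j$ carried by a good input, fix one such input $x_j$.

Sample $\omega_1,\dots,\omega_t\sim\lambda$ independently, and let $A$ have the integer rows $p\theta_{\omega_i}$. Then $Ax\bmod p$ determines every value $h_x(\omega_i)$. The decoder chooses the label $j$ that minimizes
$$\frac1t\sum_{i=1}^t|h_x(\omega_i)-h_{x_j}(\omega_i)|^2$$
and outputs a sample from $\mathcal O_j$. If there is no good input, it answers arbitrarily.

There are at most $2^S$ labels. By Hoeffding's inequality, $t=O_\eta(S)$ samples suffice for the following to hold: for each fixed $x$, with probability at least $1-\eta$, all these averages are within $\eta^2$ of their means.

Suppose this happens and $x$ is good. Since $\|h_x-h_{x_{J(x)}}\|\le2\eta$, the chosen label satisfies $\|h_x-h_{x_j}\|^2\le6\eta^2$. Therefore
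$$\|\phi_{J(x)}-\phi_j\|\le(2+\sqrt6)\eta<5\eta .$$
By (6) and (C), the total error is at most $\delta+\varepsilon+\eta+\eta+5\eta\le\delta+8\eta$. $\blacksquare$
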